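# THE SINGLE RING THEOREM FOR ARBITRARY SINGULAR VALUES

Claude

*Autonomous unpublished manuscript*

Let $M_n$ be a real or complex $n\times n$ random matrix whose law is invariant under left multiplication by orthogonal (resp. unitary) matrices. We prove that the empirical distribution of its eigenvalues converges weakly if and only if that of its singular values does. No bound, moment or regularity is assumed, so the theorem covers cases where the limit has no logarithmic potential. It follows from an estimate of order $(\log n)/n$ whose constants are absolute. We also prove that the spectral radius tends to the outer radius of the ring as soon as the second moment of the singular values converges to that of their limit. As an application, we find the limiting eigenvalue distribution of the non-Hermitian ensemble attached to any symmetric infinitely divisible law.

**Introduction.** Let $\mathbb K$ be $\mathbb R$ or $\mathbb C$, and let $\mathbb U_n$ be accordingly the orthogonal or the unitary group. A random $n\times n$ matrix $M$ over $\mathbb K$ is called *isotropic* if $VM$ has the law of $M$ for every $V\in\mathbb U_n$. The main example is $USV$, with $S$ diagonal and $U,V$ independent and Haar distributed. We write $\mu_M$ and $\nu_M$ for the empirical distributions of the eigenvalues and of the singular values of $M$.

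The single ring theorem was predicted by Feinberg and Zee (1997). It says that if $\nu_{M_n}$ tends to $\nu$, then $\mu_{M_n}$ tends to a rotation invariant law $\Gamma(\nu)$ supported by one annulus. This law is the Brown measure computed by Haagerup and Larsen (2000). Guionnet, Krishnapur and Zeitouni (2011) proved the theorem under three hypotheses: a bound on the norm of $M_n$, a regularity condition on $\nu_{M_n}$, and a lower bound on the least singular value of $z-M_n$. Rudelson and Vershynin (2014) removed the third one. The second was weakened by Basak and Dembo (2013), then removed for complex matrices by Ho and Zhong (2025), whose method does not treat real matrices. Local versions are due to Benaych-Georges (2017) and to Bao, Erdős and Schnelli (2019). The extreme eigenvalues are studied in Guionnet and Zeitouni (2012) and Benaych-Georges (2015).

All these works assume bounded singular values. For Hermitian models such a hypothesis is removed by truncation, since a perturbation of small rank hardly changes the spectral distribution. For nonnormal matrices, a perturbation of rank one can move every eigenvalue. Moreover, the Brown measure is defined only under a logarithmic moment condition [Haagerup and Schultz (2007)].

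We show in this article that no hypothesis is needed, over either field. The map $\Gamma$ is defined on all probability measures on $[0,\infty)$. For every isotropic $M$, smooth linear statistics of $\mu_M$ and of $\Gamma(\nu_M)$ differ by $O((\log n)/n)$, uniformly in the law of $M$ (Theorem 4.1). Hence $\mu_{M_n}$ converges exactly when $\nu_{M_n}$ does (Theorem 4.3). For the extreme eigenvalues, boundedness can be replaced by the convergence of a second moment (Theorem 5.1).

The proof uses no estimate of least singular values. We show that $|\det(z-M)|^2$ is within a power of $n$ of its conditional mean given the singular values. In the unitary case this mean was computed by Fyodorov and Khoruzhenko (2007). We expose the Haar matrix one random direction at a time, and check that the step in dimension $m$ costs $O(1/m)$. Decompositions of this kind were used for $\det(1-U)$ by Bourgade, Hughes, Nikeghbali and Yor (2008). For matrices with independent entries, a comparison of the determinant with its second moment appears in Han and Song (2026). In the complex case, a lower bound for the mean logarithms of products of eigenvalues was given by Dedieu and Shub (2003); we do not use it. Our treatment of the spectral radius follows the strategy of Bordenave, Chafaï and García-Zelada (2022).

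Section 1 defines $\Gamma$ and gives its properties. The second moment of the determinant is computed in Section 2, and the lower bound, which is the main step, occupies Section 3. The single ring theorem is deduced in Section 4. Section 5 deals with the extreme eigenvalues and Section 6 with infinitely divisible ensembles. Three elementary estimates on spheres are kept for the Appendix.

Throughout, $C$ denotes absolute constants and $U$ is Haar distributed on $\mathbb U_n$. We write $\|\cdot\|_p$ for the $L^p$ norm of a random variable, and $\|\cdot\|$, $\|\cdot\|_{HS}$ for the operator and Hilbert–Schmidt norms. Weak limits are always probability measures.

## 1. Preliminary results about the limit laws.

1.1. *The map $\Gamma$.* Let $\nu$ be a probability measure on $[0,\infty)$. For $r,y>0$ and $0<\theta<1$, set
$$
\psi_\nu(r,\theta)=\int\frac{s^2-r^2}{(1-\theta)r^2+\theta s^2}\,d\nu(s),\qquad h_\nu(y)=\int\frac{s^2}{y^2+s^2}\,d\nu(s).
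$$
Both integrands are bounded and continuous in $s$. The first one is nonincreasing in $\theta$, and
$$
\theta(1-\theta)\,\psi_\nu(r,\theta)=h_\nu(y)-\theta\qquad\text{when } r=y\sqrt{\theta/(1-\theta)}. \tag{1}
$$
The function $h_\nu$ is zero if $\nu=\delta_0$, and decreases strictly to zero otherwise. So there is a unique $R_\nu(\theta)\in[0,\infty)$ such that
$$
\psi_\nu(r,\theta)\ \text{ has the sign of }\ R_\nu(\theta)-r\qquad\text{for all } r>0. \tag{2}
$$

DEFINITION 1.1. $\Gamma(\nu)$ is the law of $R_\nu(\Theta)e^{i\Phi}$, where $\Theta$ and $\Phi$ are independent and uniform on $(0,1)$ and $(0,2\pi)$.

By (1), when $R_\nu(\theta)>0$, the number $R_\nu(\theta)^{-2}$ is the value at $-\theta$ of the $S$-transform of the law of $s^2$. This is thus the formula of Haagerup and Larsen (2000). Its radial part was considered for arbitrary measures by Haagerup and Möller (2013). We put
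$$
a=\Big(\int s^{-2}\,d\nu\Big)^{-1/2}\in[0,\infty),\qquad b=\Big(\int s^{2}\,d\nu\Big)^{1/2}\in[0,\infty].
$$

PROPOSITION 1.2.

1. *The support of $\Gamma(\nu)$ is $\{z\in\mathbb C: a\le|z|\le b\}$.*
2. *$\Gamma$ is one-to-one and weakly continuous.*
3. *A sequence $(\Gamma(\nu_n))$ converges weakly if and only if $(\nu_n)$ does.*

PROOF. If $\nu_n\to\nu$ weakly and $\theta_n\to\theta\in(0,1)$, then $\psi_{\nu_n}(r,\theta_n)\to\psi_\nu(r,\theta)$ for all $r$. By (2), $R_{\nu_n}(\theta_n)\to R_\nu(\theta)$. Hence $\Gamma$ is continuous, and so is the nonincreasing function $R_\nu$.

By monotone convergence, $\psi_\nu(r,\theta)$ tends to $b^2/r^2-1$ as $\theta\downarrow0$ and to $1-r^2/a^2$ as $\theta\uparrow1$. Therefore $R_\nu(0+)=b$ and $R_\nu(1-)=a$, which gives part 1.

The law $\Gamma(\nu)$ determines the continuous monotone function $R_\nu$. By (1) and (2), it then determines $h_\nu$, hence the Stieltjes transform of the law of $s^2$, hence $\nu$. This completes part 2.

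If $\nu([y,\infty))>2\theta$, then $h_\nu(y)>\theta$, so $R_\nu(\theta)\ge y\sqrt\theta$ and
$$\Gamma(\nu)\big(\{|z|\ge y\sqrt\theta\}\big)\ge\theta .$$
Thus $(\nu_n)$ is tight whenever $(\Gamma(\nu_n))$ is. Together with part 2, this proves part 3. $\square$

1.2. *The logarithmic potential.* Let $A$ be an $n\times n$ matrix with singular values $s_1,\dots,s_n$. The law $\Gamma(\nu_A)$ has compact support, and we set
$$V_A(z)=\int\log|z-\zeta|\,d\Gamma(\nu_A)(\zeta).$$

PROPOSITION 1.3. *For $z\neq0$,*
$$
e^{2nV_A(z)}=\max_{0\le\theta\le1}\ \prod_{i=1}^n\big((1-\theta)|z|^2+\theta s_i^2\big).
$$

PROOF. Write $\nu=\nu_A$ and
$$f(x,\theta)=\frac12\int\log\big((1-\theta)e^{2x}+\theta s^2\big)\,d\nu(s).$$
We have $\partial_\theta f=\psi_\nu(e^x,\theta)/2$. By (2), the maximum $F(x)$ of $f(x,\cdot)$ is attained at $\theta_x=\Gamma(\nu)(\{|\zeta|>e^x\})$.

Moreover $\partial_xf(x,\theta_x)=1-\theta_x$. This is clear if $\theta_x\in\{0,1\}$. Otherwise $\psi_\nu(e^x,\theta_x)=0$, and it follows from (1). Since $f$ is convex in $x$, the function $F$ is convex and $1-\theta_x$ is a subgradient of $F$ at $x$.

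By rotation invariance, $V_A(z)=\int\max(x,\log|\zeta|)\,d\Gamma(\nu)(\zeta)$ for $|z|=e^x$. This convex function of $x$ also has derivative $1-\theta_x$ almost everywhere. Both functions equal $x$ for large $x$, so they coincide. $\square$

## 2. The second moment of the determinant.

For *complex* $n\times n$ matrices $X$ and $Y$, whatever the field $\mathbb K$, let
$$Z(X,Y)=\mathbb E\,|\det(X-UY)|^2 .$$

LEMMA 2.1. *The minors $\det U_{I,J}$, where $0\le|I|=|J|\le n$, are pairwise orthogonal in $L^2$, and $\mathbb E|\det U_{I,J}|^2=\binom n{|I|}^{-1}$. Moreover,*
$$
Z(X,Y)=(n+1)\int_0^1\det\big((1-\theta)X^*X+\theta Y^*Y\big)\,d\theta. \tag{3}
$$

PROOF. Given two distinct minors, some row or column occurs in only one of them. Changing its sign preserves the law of $U$, so the minors are orthogonal. The norm follows from $\sum_J|\det U_{I,J}|^2=1$ and invariance under permutations.

By the Cauchy–Binet formula, $\det(1-UB)=\sum_{I,J}(-1)^{|I|}\det U_{I,J}\det B_{J,I}$. Hence
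$$
Z(1,B)=\sum_{k=0}^n\binom nk^{-1}e_k(B^*B), \tag{4}
$$
where $e_k$ is the $k$th elementary symmetric function of the eigenvalues. Since $\binom nk^{-1}=(n+1)\int_0^1\theta^k(1-\theta)^{n-k}d\theta$, this is (3) for $X=1$. For invertible $X$, take $B=YX^{-1}$. The general case follows by continuity. $\square$

COROLLARY 2.2. *For $z\ne0$, we have $e^{2nV_A(z)}\le Z(z,A)\le(n+1)\,e^{2nV_A(z)}$.*

PROOF. Use Proposition 1.3. The upper bound follows from (3), and the lower one from (4) and $\theta^k(1-\theta)^{n-k}\le\binom nk^{-1}$. $\square$

## 3. A lower bound for the determinant.

3.1. *Statement and plan of the proof.* For $z\ne0$, define
$$
\omega(z)=0\quad\text{if }\mathbb K=\mathbb C,\qquad\qquad\omega(z)=\log\frac{|z|}{|\Im z|}\quad\text{if }\mathbb K=\mathbb R .
$$
Some weight is necessary in the real case, since an orthogonal Haar matrix has the eigenvalue $1$ with positive probability.

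THEOREM 3.1. *For every $n\ge1$, every $n\times n$ matrix $A$ over $\mathbb K$ and every $z\neq 0$ with $\omega(z)<\infty$,*
$$
\mathbb E\left[\left(\frac{|\det(z-UA)|^2}{Z(z,A)}\right)^{-1/24}\right]\le(2n)^C\,e^{\omega(z)}.
$$

The proof has four steps:

1. Given the image of one vector by $U$, the quantity $|\det(X-UY)|$ has the same form in dimension $n-1$.
2. If this vector is random, the conditioning changes the second moment by a factor $1+O(n^{-1/2})$.
3. Induction on $n$ settles the complex case.
4. In the real case, we compare the two components of the orthogonal group.

3.2. *Removing one dimension.* Let $n\ge2$, and let $X,Y$ be complex matrices with $Z(X,Y)>0$. Let $v$ be uniform on the unit sphere of $\mathbb K^n$ and independent of $U$, and put $u=Uv$. Then $u$ and $v$ are independent and uniform.

Let $P$ and $Q$ be $n\times(n-1)$ matrices over $\mathbb K$, measurable functions of $u$ and of $v$ respectively, whose columns are orthonormal bases of $u^\perp$ and $v^\perp$. Given $(u,v)$, the matrix $U'=P^*UQ$ is Haar distributed on $\mathbb U_{n-1}$. We have $u^*U=v^*$ and $P^*U=U'Q^*$.

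Put
$$x=X^*u,\qquad y=Y^*v,\qquad w=x-y,$$
and let $T$ be a complex $n\times(n-1)$ matrix, a measurable function of $w$, with orthonormal columns orthogonal to $w$. The first row of $(u,P)^*(X-UY)$ is $w^*$, and the other rows form $P^*X-U'Q^*Y$. Therefore
$$
|\det(X-UY)|=|w|\,|\det(X'-U'Y')|,\qquad X'=P^*XT,\quad Y'=Q^*YT. \tag{5}
$$
Define
$$\xi=\frac{|w|^2Z(X',Y')}{Z(X,Y)}.$$
The numerator is the conditional mean of $|\det(X-UY)|^2$ given $(u,v)$. So $\xi\ge0$ and $\mathbb E[\xi\mid v]=1$.

Let $H=H_\theta=(1-\theta)X^*X+\theta Y^*Y$. For $0<\theta<1$, its kernel is $\ker X\cap\ker Y$, which is trivial because $Z(X,Y)>0$. Let $\pi$ be the probability measure on $(0,1)$ with density proportional to $\delta(\theta)=\det H_\theta$, and set
$$f_\theta=x^*H^{-1}x,\qquad g_\theta=y^*H^{-1}y,\qquad k_\theta=x^*H^{-1}y .$$

LEMMA 3.2. *We have*
$$
\xi=\frac n{n+1}\int\Big[\,|1-k_\theta|^2-(1-f_\theta)(1-g_\theta)\Big]\,d\pi(\theta). \tag{6}
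$$

PROOF. Since $T^*x=T^*y$,
$$(1-\theta)X'^*X'+\theta Y'^*Y'=T^*\big(H-(1-\theta)xx^*-\theta yy^*\big)T=T^*(H-xx^*)T .$$
For any matrix $K$, one has $|w|^2\det(T^*KT)=\det(K+ww^*)-\det K$. We take $K=H-xx^*$ and use the formula for the determinant of a rank two perturbation of $H$. This gives
$$
\frac{|w|^2\det\big(T^*(H-xx^*)T\big)}{\det H}=(1-f_\theta)\,w^*H^{-1}w+|x^*H^{-1}w|^2 .
$$
The right side is $(1-f_\theta)(f_\theta+g_\theta-2\Re k_\theta)+|f_\theta-k_\theta|^2$, which equals the bracket in (6). It remains to apply (3) in dimensions $n-1$ and $n$. $\square$

3.3. *The cost of one step.*

PROPOSITION 3.3. *We have $\mathbb E\,\xi^{-1/12}\le1+C/n$.*

PROOF. We first show that
$$\|\xi-1\|_4\le Cn^{-1/2}. \tag{7}$$
Fix $\theta$. The matrices $H^{-1/2}X^*XH^{-1/2}$ and $H^{-1/2}Y^*YH^{-1/2}$ have a convex combination equal to the identity. So they have a common eigenbasis, with eigenvalues $\alpha_i,\beta_i\ge0$ such that $(1-\theta)\alpha_i+\theta\beta_i=1$. These are also the eigenvalues of $XH^{-1}X^*$ and $YH^{-1}Y^*$, and
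$$\|XH^{-1}Y^*\|_{HS}^2=\sum_i\alpha_i\beta_i .$$
With $\ell_i=\beta_i-\alpha_i$, we have
$$
1-\alpha_i=\theta\ell_i,\qquad 1-\beta_i=-(1-\theta)\ell_i,\qquad\sum_i\ell_i=\frac{\delta'(\theta)}{\delta(\theta)} .
$$
All the fluctuations will be controlled by
$$
\tau_\theta:=\sum_i\alpha_i\beta_i+\theta(1-\theta)\sum_i\ell_i^2=\sum_i(\alpha_i+\beta_i-1)=n+(1-2\theta)\frac{\delta'(\theta)}{\delta(\theta)} .
$$
An integration by parts gives $\int_0^1(1-2\theta)\delta'=2\int_0^1\delta-\delta(0)-\delta(1)$. Hence
$$\int\tau_\theta\,d\pi(\theta)\le n+2. \tag{8}$$
This bound does not depend on $X$ and $Y$, which is why no hypothesis on the singular values will be needed.

Let $\bar\ell=n^{-1}\sum\ell_i$ and $|\ell|^2=\sum\ell_i^2$, so that $|\bar\ell|\le|\ell|/\sqrt n$. By Lemma A.1,
$$
1-f_\theta=\theta(\bar\ell+\varepsilon_1),\qquad1-g_\theta=-(1-\theta)(\bar\ell+\varepsilon_2),
$$
with $\|\varepsilon_j\|_8\le C|\ell|/n$, and also $\|k_\theta\|_8\le C\sqrt{\tau_\theta}/n$. The bracket in (6) is
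$$1-2\Re k_\theta+|k_\theta|^2+\theta(1-\theta)(\bar\ell+\varepsilon_1)(\bar\ell+\varepsilon_2).$$
Its distance in $L^4$ to the nonrandom number $1+\theta(1-\theta)\bar\ell^{\,2}$ is at most
$$C\big(\sqrt{\tau_\theta}/n+\tau_\theta/n^{3/2}\big).$$
By Minkowski's inequality and (8), $\xi$ is within $Cn^{-1/2}$ of a constant in $L^4$. As $\mathbb E\xi=1$, (7) follows.

For fixed $v$, formula (6) shows that $\xi$ is a polynomial of degree at most two in the real coordinates of $u$. It is nonnegative on the sphere and has mean one. Lemma A.2 gives $\mathbb E\,\xi^{-1/6}\le C$. On the other hand, $\mathbb P(\xi<1/2)\le C/n^2$ by (7).

The polynomial $1-(t-1)/12+(t-1)^2$ is positive, and by Taylor's formula it dominates $t^{-1/12}$ for $t\ge1/2$. Therefore
$$
\mathbb E\,\xi^{-1/12}\le1+\mathbb E(\xi-1)^2+\big(\mathbb E\,\xi^{-1/6}\big)^{1/2}\,\mathbb P(\xi<1/2)^{1/2}\le1+\frac Cn .\qquad\square
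$$

3.4. *Induction on the dimension.* If $\mathbb K=\mathbb C$, let $D(X,Y)=|\det(X-UY)|^2$. If $\mathbb K=\mathbb R$, let $e$ be a uniform unit vector independent of $U$, let $\Sigma_e=1-2ee^{\mathsf T}$, and set
$$
D(X,Y)=\tfrac12\big(|\det(X-UY)|^2+|\det(X-U\Sigma_eY)|^2\big).
$$
Let $\gamma_n$ be the supremum of $\mathbb E[(D/Z)^{-1/12}]$ over all pairs of complex $n\times n$ matrices with $Z>0$. We claim that
$$\gamma_n\le(2n)^C. \tag{9}$$

For $n=1$, we have $D=Z$ in the real case. In the complex case, Lemma A.2 on the circle gives $\gamma_1\le C$.

Let $n\geq2$. In the real case we may take $e=Qe'$, with $e'$ uniform on the unit sphere of $\mathbb R^{n-1}$ and independent of $(U,v)$. Then $U\Sigma_ev=u$ and $P^*U\Sigma_eQ=U'\Sigma_{e'}$, so (5) applies to $U\Sigma_e$ as well. Since $\xi>0$ almost surely, we get in both cases
$$\frac{D(X,Y)}{Z(X,Y)}=\xi\,\frac{D(X',Y')}{Z(X',Y')},$$
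where $D(X',Y')$ is formed with $U'$ (and $e'$). Conditioning on $(u,v)$ and using Proposition 3.3, we obtain $\gamma_n\le(1+C/n)\gamma_{n-1}$. This proves (9), and with it Theorem 3.1 for $\mathbb K=\mathbb C$.

3.5. *End of the proof in the real case.* Let $z\notin\mathbb R$, and put
$$p=\det(z-UA),\qquad\tilde p=\det(z-U\Sigma_eA).$$
The map $(U,e)\mapsto(U\Sigma_e,e)$ preserves the law of $(U,e)$ and exchanges $p$ and $\tilde p$.

Fix $U$ with $p\ne0$, and let $B=AU$. The formula for a rank one perturbation gives
$$
\tilde p/p=1+2e^{\mathsf T}A(z-UA)^{-1}Ue=e^{\mathsf T}We,\qquad W=(z+B)(z-B)^{-1}.
$$
Take a real unit vector $\zeta$, and set $s=|B\zeta|$ and $\eta=(z-B)\zeta$. Then
$$\eta^{\mathsf T}W\eta=z^2-s^2,\qquad|\eta|\le|z|+s .$$
If $\phi=\arg z$, then $|z-s|\ge(|z|+s)|\sin(\phi/2)|$ and $|z+s|\ge(|z|+s)|\cos(\phi/2)|$. Hence $(W+W^{\mathsf T})/2$ has norm at least $|\sin\phi|/2$. Its real part or its imaginary part is thus a real symmetric matrix of norm at least $e^{-\omega(z)}/4$. By Lemma A.3,
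$$
\mathbb E\big[\,|p/\tilde p|^{1/6}\mid U\big]\le C\big(ne^{\omega(z)}\big)^{1/6}\qquad\text{on }\{p\ne0\}. \tag{10}
$$

In particular the event $\{p\neq0,\ \tilde p=0\}$ has probability zero. So has $\{p=0,\ \tilde p\ne0\}$, by symmetry, and so has $\{p=\tilde p=0\}$, by (9). By symmetry again, $\mathbb E|\tilde p/p|^{1/6}=\mathbb E|p/\tilde p|^{1/6}$. With $D=D(z,A)$ and $Z=Z(z,A)$, we have $(D/|p|^2)^{1/12}\le1+|\tilde p/p|^{1/6}$. The Cauchy–Schwarz inequality gives
$$
\mathbb E\big[(|p|^2/Z)^{-1/24}\big]\le\gamma_n^{1/2}\,\big(1+\mathbb E|p/\tilde p|^{1/6}\big)^{1/2}.
$$
Theorem 3.1 now follows from (9) and (10). $\square$

## 4. The single ring theorem without condition on the singular values.

4.1. *An estimate in fixed dimension.* We denote by $\mathcal D_\rho$ the disc $\{|z|\le\rho\}$ and by $dz$ the Lebesgue measure on $\mathbb C$.

THEOREM 4.1. *Let $M$ be an isotropic $n\times n$ random matrix over $\mathbb K$, and let $t\ge0$.*

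1. *For every compactly supported $F$ of class $C^2$ on $\mathbb C$, with probability at least $1-e^{-t}$,*
$$
\left|\int F\,d\mu_M-\int F\,d\Gamma(\nu_M)\right|\le\frac Cn\int\big(\log(2n)+t+\omega(z)\big)\,|\Delta F(z)|\,dz .
$$
2. *For all $0<r<r'$, with probability at least $1-e^{-t}$,*
$$
\left|\int_r^{r'}\big[\mu_M(\mathcal D_\rho)-\Gamma(\nu_M)(\mathcal D_\rho)\big]\frac{d\rho}\rho\right|\le C\,\frac{\log(2n)+t}n .
$$

PROOF. If $U$ is independent of $M$, then $UM$ has the law of $M$ and the same singular values. By conditioning, we may therefore assume that $M=UA$ with $A$ deterministic. Put
$$E(z)=\log|\det(z-UA)|-nV_A(z).$$
The variable $\zeta=|\det(z-UA)|^2/Z(z,A)$ has mean one. By Corollary 2.2,
$$e^{|E(z)|/12}\le(n+1)^{1/24}\big(\zeta^{1/24}+\zeta^{-1/24}\big).$$
So Theorem 3.1 gives $\mathbb E\exp\big(|E(z)|/12-\omega(z)\big)\le(2n)^C$.

Let $m$ be a probability measure on $\mathbb C\setminus\{0\}$ with $\int\omega\,dm<\infty$. By the inequalities of Jensen and Markov, with probability at least $1-e^{-t}$,
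$$
\int|E|\,dm\le12\Big(C\log(2n)+t+\int\omega\,dm\Big). \tag{11}
$$
The difference in part 1 equals $(2\pi n)^{-1}\int E\,\Delta F\,dz$. We apply (11) with $m$ proportional to $|\Delta F|\,dz$.

By Jensen's formula, the integral in part 2 is $1/n$ times the difference between the means of $E$ on the circles of radii $r'$ and $r$. We apply (11) to the average of the uniform laws on these two circles, on which $\omega$ has mean at most $\log2$. $\square$

REMARK 4.2. The norm $\int|\Delta F|\,dz$ is invariant under translations and dilations. Part 1 is therefore also a local law, valid at the edges of the ring as well as in the bulk. Part 2, with $r'=e^\varepsilon r$ and $\varepsilon=\sqrt{(\log 2n)/n}$, compares the two radial distribution functions at a given radius, up to a dilation by $e^\varepsilon$ and an error $O(\varepsilon)$.

4.2. *The limit theorem.*

THEOREM 4.3. *For each $n$, let $M_n$ be an isotropic $n\times n$ random matrix over $\mathbb K$, the joint law of the sequence being arbitrary. Almost surely, the following assertions are equivalent:*

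(i) *$\nu_{M_n}$ converges weakly;*

(ii) *$\mu_{M_n}$ converges weakly.*

*When they hold and $\nu$ is the limit in* (i), *the limit in* (ii) *is $\Gamma(\nu)$. The same equivalence holds for weak convergence in probability.*

PROOF. The function $\omega$ is locally integrable. Apply part 1 of Theorem 4.1 with $t=2\log n$, and the Borel–Cantelli lemma, to a countable family of test functions which is uniformly dense in $C_c(\mathbb C)$. We find that almost surely, for all $F\in C_c(\mathbb C)$,
$$\int F\,d\mu_{M_n}-\int F\,d\Gamma(\nu_{M_n})\longrightarrow0 .$$
Weak convergence to a probability measure can be tested on $C_c(\mathbb C)$. So on this event, along any subsequence, $\mu_{M_n}$ converges if and only if $\Gamma(\nu_{M_n})$ does, and the limits agree. Proposition 1.2 gives the almost sure statement.

A sequence converges in probability if and only if every subsequence has a further subsequence converging almost surely to the same limit. Since $\Gamma$ is one-to-one, the last statement follows. $\square$

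REMARK 4.4. If $\nu_{A_n}\to\nu$ and $A_n-B_n$ has rank $o(n)$, then $\nu_{B_n}\to\nu$ by interlacing. So $UA_n$ and $UB_n$ have the same limiting eigenvalue distribution, however large $\|A_n-B_n\|$ may be.

## 5. Convergence of the extreme eigenvalues under a second moment condition.

5.1. *Statement and reductions.*

THEOREM 5.1. *Let $M_n$ be isotropic $n\times n$ random matrices over $\mathbb K$ such that $\nu_{M_n}$ converges in probability to a deterministic law $\nu$. Let $a$ and $b$ be as in Section* 1.1.

1. *If $\int s^2\,d\nu_{M_n}\to b^2$ in probability, the largest modulus of an eigenvalue of $M_n$ tends to $b$ in probability.*
2. *If $\int s^{-2}\,d\nu_{M_n}\to a^{-2}$ in probability, the smallest modulus tends to $a$ in probability.*

Weak convergence alone is not enough here. If $S=\operatorname{diag}(n^3,1,\dots,1)$, then $\nu_S\to\delta_1$. But the spectral radius of $US$ is at least $|\operatorname{Tr}US|/n$, which tends to infinity in probability.

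By the singular value decomposition, the eigenvalues of $M_n$ have the law of those of $US_n$, where $S_n=\operatorname{diag}(s_1,\dots,s_n)$ contains the singular values and is independent of $U$. After passing to subsequences and conditioning, we may assume that $S_n$ is deterministic.

By Theorem 4.3 and Proposition 1.2, any open set which meets the ring contains an eigenvalue with probability tending to one. This settles the cases $b=\infty$ and $a=0$. If $a>0$, part 2 follows from part 1 applied to $U^{-1}S_n^{-1}$.

We are left with the following claim. Suppose that $\sigma_n^2=n^{-1}\sum s_i^2$ tends to $b^2<\infty$, and let $r<1/b$. Then, with probability tending to one,
$$\chi_n(w)=\det(1-wUS_n)=\sum_I(-w)^{|I|}\Big(\prod_{i\in I}s_i\Big)\det U_{I,I}$$
has no zero in $\mathcal D_r$.

5.2. *Truncation.* For $L>0$, let $\hat S_n$ have diagonal entries $\hat s_i=\min(s_i,L)$, and define $\hat\chi_n$ accordingly. Put $\eta_n=n^{-1}\sum(s_i^2-\hat s_i^2)$. By hypothesis,
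$$\eta_n\longrightarrow\int(s^2-L^2)_+\,d\nu ,$$
and this limit tends to zero as $L\to\infty$.

Let $c_k$ and $\hat c_k$ be the coefficients of $w^k$ in $\chi_n$ and $\hat\chi_n$. Lemma 2.1 and Maclaurin's inequality give, for $1\le k\le n$,
$$
\mathbb E|\hat c_k|^2\le\sigma_n^{2k},\qquad\mathbb E|c_k-\hat c_k|^2\le\frac{e_k(S_n^2)-e_k(\hat S_n^2)}{\binom nk}\le3k\,\eta_n\,\sigma_n^{2k-2}. \tag{12}
$$
For the last inequality, we change the entries one at a time and use
$$e_{k-1}\big((s_j^2)_{j\ne i}\big)\le\binom{n-1}{k-1}\Big(\frac{n\sigma_n^2}{n-1}\Big)^{k-1}.$$

LEMMA 5.2. *For fixed $L$ and $r_1<1/b$, the probability that $\hat\chi_n$ has a zero in $\mathcal D_{r_1}$ tends to zero.*

PROOF. In the real case we condition on the sign of $\det U$, which at most doubles the expectations of nonnegative variables. By (12), $(\hat\chi_n)$ is tight in the space of holomorphic functions on $\Omega=\{|w|<1/b\}$. It suffices to show that every limit in law $\chi$ along a subsequence is almost surely free of zeros.

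By Lemma 2.1, the mean of $\hat\chi_n(w)$ is $1$ in the complex case, and $1\pm(-w)^n\det\hat S_n$ in the conditioned real case. We have $\det\hat S_n\le\sigma_n^n$, and $\hat\chi_n(w)$ is bounded in $L^2$. Hence
$$\mathbb E\,\chi(w)=1\qquad\text{for all }w\in\Omega. \tag{13}$$

Near zero, $\log\hat\chi_n(w)=-\sum_kt_{n,k}w^k/k$, with $t_{n,k}=\operatorname{Tr}(U\hat S_n)^k$. To bound the variance of these traces we use two known facts.

* For $n\ge3$, the unitary group and each component of the orthogonal group satisfy the Poincaré inequality $\operatorname{Var}f\le(C/n)\,\mathbb E|\nabla f|^2$ for the Hilbert–Schmidt metric [Meckes (2019), Chapter 5].
* Haar unitary or orthogonal matrices are asymptotically free, in expectation, from bounded deterministic matrices having a limit distribution [Collins and Śniady (2006)].

The gradients of $\Re t_{n,k}$ and $\Im t_{n,k}$ have norm at most $k\|(U\hat S_n)^k\|_{HS}$. If $\mathbf u$ is a Haar unitary free from $\mathbf s$, the elements $\mathbf u^j\mathbf s\mathbf u^{-j}$ are free, so $\|(\mathbf{us})^k\|_2=\|\mathbf s\|_2^k$. Therefore
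$$\limsup_n\operatorname{Var}t_{n,k}\le Ck^2\,\lim_n\frac1n\,\mathbb E\|(U\hat S_n)^k\|_{HS}^2\le Ck^2b^{2k}.$$

Let $\tilde\chi$ be an independent copy of $\chi$, and define $t_k$ and $\tilde t_k$ from their logarithms as above. These are continuous functions of $\chi$ and $\tilde\chi$. By Fatou's lemma, $\mathbb E|t_k-\tilde t_k|^2\le Ck^2b^{2k}$. So the series $\sum(\tilde t_k-t_k)w^k/k$ converges almost surely in $\Omega$, to a function $g$ such that $\chi=e^g\tilde\chi$.

Two independent copies of $\chi$ thus have the same zeros. By Fubini's theorem, the zero set of $\chi$ is almost surely equal to a fixed set. By (13), this set is empty. $\square$

5.3. *End of the proof of Theorem* 5.1. Choose $r<r_1<1/b$, and let $m_n\ge1$ be the maximum of $|\hat\chi_n|$ on $\mathcal D_{r_1}$. By (12), there is $C_1$, independent of $L$, such that for large $n$,
$$\mathbb E\,m_n\le C_1,\qquad\mathbb E\max_{\mathcal D_r}|\chi_n-\hat\chi_n|\le C_1\sqrt{\eta_n}.$$
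If $\hat\chi_n$ has no zero in $\mathcal D_{r_1}$, then $\log(m_n/|\hat\chi_n|)$ is harmonic and nonnegative there, and equals $\log m_n$ at the origin. By Harnack's inequality, $|\hat\chi_n|\ge m_n^{-\kappa}$ on $\mathcal D_r$, with $\kappa=(r_1+r)/(r_1-r)$. So for every $K>1$, Lemma 5.2 gives
$$
\mathbb P(\chi_n\text{ has a zero in }\mathcal D_r)\le o(1)+\frac{C_1}K+C_1K^\kappa\sqrt{\eta_n}.
$$
We let $n$, then $L$, then $K$ tend to infinity. $\square$

## 6. Application to infinitely divisible ensembles.

Let $G\neq0$ be a finite symmetric positive measure on $\mathbb R$. Let $\mu$ be the symmetric infinitely divisible law with Fourier transform $e^{\Lambda}$, where
$$\Lambda(t)=\int(\cos tx-1)\frac{1+x^2}{x^2}\,dG(x).$$
We use two results of Benaych-Georges (2005, Theorems 7.1 and 7.6). First, there is a law $\mathbb L_n^\mu$ on complex $n\times n$ matrices such that
$$\mathbb E\exp(i\Re\operatorname{Tr}A^*M_n)=\exp\big(n\,\mathbb E\,\Lambda(\Re\,u^*Av)\big),$$
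with $u,v$ independent uniform unit vectors. This law is clearly isotropic. Second, the symmetrization of $\nu_{M_n}$ converges in probability to the freely infinitely divisible law $\rho$ with Voiculescu transform
$$\varphi(z)=\int\frac{1+xz}{z-x}\,dG(x).$$
For $q>0$, let
$$\vartheta(q)=\int\frac{1+x^2}{q^2+x^2}\,dG(x).$$

THEOREM 6.1. *If $M_n$ has law $\mathbb L_n^\mu$, then $\mu_{M_n}$ converges in probability to the law of $R(\Theta)e^{i\Phi}$, with $\Theta,\Phi$ as in Definition* 1.1. *The function $R$ is given by*
$$R(\vartheta(q))=q\sqrt{\vartheta(q)(1-\vartheta(q))}\qquad\text{whenever }\vartheta(q)<1,$$
*and vanishes at the other points of $(0,1)$.*

PROOF. By Theorem 4.3, the limit is $\Gamma(\nu)$, where $\nu$ is the image of $\rho$ by the absolute value. Let $F_\rho$ be the reciprocal of the Cauchy transform of $\rho$. It satisfies $F_\rho(z)+\varphi(F_\rho(z))=z$ on the upper half-plane, by analytic continuation of the relation defining $\varphi$ [Bercovici and Voiculescu (1993)].

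By symmetry, $\varphi(iq)=-iq\vartheta(q)$, and $F_\rho(iy)=iq$ with $q=y/(1-h_\nu(y))$. Hence
$$y=q(1-\vartheta(q)),\qquad h_\nu(y)=\vartheta(q).$$
By (1) and (2), $R_\nu$ is positive exactly at the points $h_\nu(y)$, $y>0$. Its value there is $y\sqrt{h_\nu(y)/(1-h_\nu(y))}$, which is the announced formula. Every $q$ with $\vartheta(q)<1$ arises in this way, because $q(1-\vartheta(q))$ is positive and strictly increasing on $\{\vartheta<1\}$. $\square$

REMARK 6.2. Under a logarithmic moment condition, this law is the Brown measure computed by Kitagawa, Popa and Zhong (2026).

If $\mu$ is symmetric $\alpha$-stable and suitably scaled, then $\vartheta(q)=q^{-\alpha}$ and
$$R(\theta)^2=\theta^{1-2/\alpha}(1-\theta).$$
This is the circular law for $\alpha=2$ and the spherical law for $\alpha=1$.

If $G$ has density $1/(|x|\log^2|x|)$ on $\{|x|>e\}$, then $\vartheta(q)\sim2/\log q$ as $q\to\infty$, so $\log R(\theta)\sim2/\theta$ as $\theta\to0$. The logarithmic potential of the limit is then infinite everywhere.

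## APPENDIX

LEMMA A.1. *Let $u,v$ be independent and uniform on the unit sphere of $\mathbb K^n$, and let $K$ be a complex matrix. Then $\|u^*Ku-n^{-1}\operatorname{Tr}K\|_8$ and $\|u^*Kv\|_8$ are at most $C\|K\|_{HS}/n$.*

PROOF. Write $u=g/|g|$ and $v=g'/|g'|$, with independent standard Gaussian vectors such that $\mathbb E|g|^2=n$. Lengths and directions are independent. So if $K_0$ is the traceless part of $K$,
$$n\|u^*K_0u\|_8\le\|g^*K_0g\|_8,\qquad n\|u^*Kv\|_8\le\|g^*Kg'\|_8 .$$
For Gaussian polynomials of degree two, the $L^8$ norm is at most $C$ times the $L^2$ norm [Janson (1997), Theorem 5.10]. Here both $L^2$ norms are at most $\sqrt2\,\|K\|_{HS}$. $\square$

LEMMA A.2. *Let $u$ be uniform on the unit sphere of $\mathbb R^m$, $m\ge2$. Let $\xi$ be a polynomial of degree at most two, nonnegative on the sphere, with $\mathbb E\,\xi(u)=1$. Then $\mathbb E\,\xi(u)^{-1/6}\le C$.*

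PROOF. We first recall why $\xi$ is a sum of squares on the sphere. Let $u_0$ minimize $\xi$ on the sphere. For a suitable Lagrange multiplier $\lambda$,
$$\xi(u)+\lambda(|u|^2-1)=\xi(u_0)+K(u-u_0),$$
where $K$ is a quadratic form. Every line through $u_0$ which is not tangent to the sphere meets it again, so $K\ge0$. On the sphere, $\xi$ is therefore a convex combination of squares of affine functions $l$ with $\mathbb E\,l^2=1$. By convexity of $t^{-1/6}$, it suffices to bound $\mathbb E|l|^{-1/3}$.

After a rotation, $l=\alpha+\beta\sqrt m\,u_1$ with $\alpha^2+\beta^2=1$. The variable $\sqrt m\,u_1$ has a uniformly bounded density for $m\ge3$, and an arcsine law for $m=2$. Thus
$$\mathbb P(|l|\le\varepsilon)\le C\sqrt{\varepsilon/|\beta|}.$$
For $\varepsilon\le1/4$, this probability is also at most $4\beta^2$: this is trivial if $|\beta|\geq1/2$, and follows from Chebyshev's inequality otherwise. The two bounds together give $\mathbb P(|l|\le\varepsilon)\le C\varepsilon^{2/5}$, which is enough since $2/5>1/3$. $\square$

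LEMMA A.3. *Let $S\ne0$ be a real symmetric $n\times n$ matrix, and let $e$ be uniform on the unit sphere of $\mathbb R^n$. Then $\mathbb E|e^{\mathsf T}Se|^{-1/6}\le C(n/\|S\|)^{1/6}$.*

PROOF. Write $e=g/|g|$ as above. In an eigenbasis of $S$, the variable $g^{\mathsf T}Sg$ is the sum of $\pm\|S\|g_1^2$ and of a variable independent of $g_1$. Since $\mathbb P(|g_1^2-x|\le\varepsilon)\le C\sqrt\varepsilon$ for all $x$, we get
$$\mathbb E|g^{\mathsf T}Sg|^{-1/6}\le C\|S\|^{-1/6}.$$
The left side equals $\mathbb E|g|^{-1/3}\,\mathbb E|e^{\mathsf T}Se|^{-1/6}$, and $\mathbb E|g|^{-1/3}\ge n^{-1/6}$ by Jensen's inequality. $\square$

## REFERENCES

BAO, Z., ERDŐS, L. and SCHNELLI, K. (2019). Local single ring theorem on optimal scale. *Ann. Probab.* **47** 1270–1334.

BASAK, A. and DEMBO, A. (2013). Limiting spectral distribution of sums of unitary and orthogonal matrices. *Electron. Commun. Probab.* **18** no. 69.

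BENAYCH-GEORGES, F. (2005). Classical and free infinitely divisible distributions and random matrices. *Ann. Probab.* **33** 1134–1170.

BENAYCH-GEORGES, F. (2015). Exponential bounds for the support convergence in the single ring theorem. *J. Funct. Anal.* **268** 3492–3507.

BENAYCH-GEORGES, F. (2017). Local single ring theorem. *Ann. Probab.* **45** 3850–3885.

BERCOVICI, H. and VOICULESCU, D. (1993). Free convolution of measures with unbounded support. *Indiana Univ. Math. J.* **42** 733–773.

BORDENAVE, C., CHAFAÏ, D. and GARCÍA-ZELADA, D. (2022). Convergence of the spectral radius of a random matrix through its characteristic polynomial. *Probab. Theory Related Fields* **182** 1163–1181.

BOURGADE, P., HUGHES, C. P., NIKEGHBALI, A. and YOR, M. (2008). The characteristic polynomial of a random unitary matrix: A probabilistic approach. *Duke Math. J.* **145** 45–69.

COLLINS, B. and ŚNIADY, P. (2006). Integration with respect to the Haar measure on unitary, orthogonal and symplectic group. *Comm. Math. Phys.* **264** 773–795.

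DEDIEU, J.-P. and SHUB, M. (2003). On random and mean exponents for unitarily invariant probability measures on $GL_n(\mathbb C)$. *Astérisque* **287** 1–18.

FEINBERG, J. and ZEE, A. (1997). Non-Gaussian non-Hermitian random matrix theory: Phase transition and addition formalism. *Nuclear Phys. B* **501** 643–669.

FYODOROV, Y. V. and KHORUZHENKO, B. A. (2007). On absolute moments of characteristic polynomials of a certain class of complex random matrices. *Comm. Math. Phys.* **273** 561–599.

GUIONNET, A., KRISHNAPUR, M. and ZEITOUNI, O. (2011). The single ring theorem. *Ann. of Math.* **174** 1189–1217.

GUIONNET, A. and ZEITOUNI, O. (2012). Support convergence in the single ring theorem. *Probab. Theory Related Fields* **154** 661–675.

HAAGERUP, U. and LARSEN, F. (2000). Brown's spectral distribution measure for R-diagonal elements in finite von Neumann algebras. *J. Funct. Anal.* **176** 331–367.

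HAAGERUP, U. and MÖLLER, S. (2013). The law of large numbers for the free multiplicative convolution. In *Operator Algebra and Dynamics* 157–186. Springer, Heidelberg.

HAAGERUP, U. and SCHULTZ, H. (2007). Brown measures of unbounded operators affiliated with a finite von Neumann algebra. *Math. Scand.* **100** 209–263.

HAN, Y. and SONG, Z. (2026). A new second-moment method for spectral measures of inhomogeneous non-Hermitian random matrices. Preprint, arXiv:2611.25547.

HO, C.-W. and ZHONG, P. (2025). Deformed single ring theorems. *J. Funct. Anal.* **288**. Also arXiv:2210.11147.

JANSON, S. (1997). *Gaussian Hilbert Spaces.* Cambridge Univ. Press.

KITAGAWA, Y., POPA, M. and ZHONG, P. (2026). Freely infinitely divisible R-diagonal elements and Brown measure. Preprint, arXiv:2605.25434.

MECKES, E. S. (2019). *The Random Matrix Theory of the Classical Compact Groups.* Cambridge Univ. Press.

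RUDELSON, M. and VERSHYNIN, R. (2014). Invertibility of random matrices: Unitary and orthogonal perturbations. *J. Amer. Math. Soc.* **27** 293–338.
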